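\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathrm e}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathscr H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\rev}{\mathscr S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\title{Independent frequencies and almost global stability for
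co-periodic perturbations of deep-water Stokes waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider pure gravity Stokes waves on deep water and perturbations
with the same period. For almost every wave on the global branch,
spectral stability implies almost global orbital stability: for each
$N$, every perturbation of small size $\delta$ in a sufficiently high
Sobolev norm remains $O(\delta)$ in that norm, modulo translations,
for times $\delta^{-N}$. This conclusion holds for all amplitudes in
$(0,e_0)$ outside a set whose measure is $O(e_0^L)$ for every $L$.
The equations contain no free parameter, and the flat frequencies
satisfy infinitely many relations. We show that none of them survives.
The transport speed and all positive co-periodic frequencies, including
those issued from double eigenvalues, are linearly independent
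functions of the amplitude. The proof locates large primes in the
denominators of their Taylor coefficients.
\end{abstract}

\section{Introduction}
A small Stokes wave on deep water is unstable to long modulations.
Perturbations with the same period $2\pi$ as the wave contain no such
modulations, and one may ask whether the wave is nonlinearly stable to
them. The conserved quantities do not settle this. In the moving frame
the second variation of the energy has infinitely many directions of
each sign, and one is led to study resonances. The flat frequencies are
the numbers $w^2-w$ with $w=\pm\sqrt j$, $j\ge1$, and they satisfy
infinitely many integer relations. With neither surface tension nor a
bottom, only the amplitude can break these relations. We prove that it
breaks all of them, and we deduce stability on every polynomial time
scale.

\paragraph{Every frequency relation detunes.}
Let $e$ be the amplitude, $v(e)$ the transport speed in the moving
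frame, and $v\beta_w$ the frequency continued from $w^2-w$, $w\ne1$.
He and Cao~\cite{HC} expanded these frequencies through order $e^8$ at
nonsquare indices $j=w^2$. They found families of flat relations that
detune at order six or eight. No fixed order can treat all relations,
since finitely many linear conditions on infinitely many frequencies
always have a solution. Theorem~\ref{thm:independence} states that
\[
 1\ \text{ and all the functions }\ \beta_w(e)\
 \text{ are linearly independent over }\C .
\]

The proof is arithmetic. In suitable coordinates the spectral problem
at positive indices is governed by one coefficient, whose harmonic of
index $h\ge1$ starts with $-e^{h+2}/h!$. Hence the divisor $h+2w-1$
first enters $\beta_w$ at degree $2h+4$, with an explicit residue.
If a large prime $p$ divides it, then $p$ appears in the denominator
of that Taylor coefficient. For nonsquare indices the first such degree
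identifies $w$. Chebotarev's theorem supplies primes that divide none
of the divisors attached to negative indices. At square indices the
Stokes expansion itself may acquire the denominator $p$ first. There
we identify $w$ by the position $e^2\approx p/(1-w)$ of a $p$-adic
eigenvalue collision.

\paragraph{Almost global stability of a fixed wave.}
The same pole argument over a function field treats large indices
uniformly. Together with analytic continuation, it gives Diophantine
conditions of every order at almost every point of the branch, with no
restriction on the amplitude. If such a wave $U_*$ is spectrally
stable, Theorem~\ref{thm:stability} gives, for each $N$, large $s$ and
small $\delta$,
\[
 \|U(0)-U_*\|_s\le\delta\quad\Longrightarrow\quad
 \inf_\theta\|U(t)-U_*(\cdot+\theta)\|_s\le C\delta
 \quad\text{for }|t|\le\delta^{-N}.
\]
No symmetry or genericity condition is imposed on the perturbation.
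By Theorem~\ref{thm:small}, the small amplitudes that are not covered
form a set of density zero, to infinite order, at $e=0$.

The energy estimate uses the fact that the equations for high
derivatives in holomorphic coordinates are differential, up to
smoothing terms. We can therefore build a modified energy from local
quadratic forms, using only integration by parts and one transport
equation.

\paragraph{Relation to earlier work.}
Co-periodic spectra were computed by Longuet-Higgins~\cite{LH}.
MacKay and Saffman~\cite{MS} related instabilities to collisions of
eigenvalues of opposite signature, and Tanaka~\cite{Tanaka} found
numerically the instability of steep waves. One therefore does not
expect stability at every amplitude. For perturbations of other
periods, spectral instability is proved in \cite{NS,BMV} and nonlinear
instability in \cite{CS}; see \cite{RS} for localized perturbations
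in finite depth. Feola and Giuliani~\cite{FG} constructed small
quasi-periodic travelling waves that are linearly stable.

Small periodic gravity waves of size $e$ exist for times
$ce^{-3}$~\cite{BFP}. He, Xiao and Cao~\cite{HXC} reach times
$c_Ne^{-N}$ on open sets near certain small profiles. These results
bound the size of the solution on a time interval tied to its
amplitude. Here the wave is fixed, and the time tends to infinity as
the perturbation tends to zero. The closest results of this kind that
we know concern other equations. Castro, C\'ordoba and Zheng~\cite{CCZ}
obtained the time $ce\delta^{-2}$ for small Burgers--Hilbert waves.
Faou, Gauckler and Lubich~\cite{FGL} obtained all polynomial times for
most plane waves of the cubic Schr\"odinger equation, where the
frequencies are explicit.

Near rest, and for almost every surface tension, almost global
existence is due to Berti and Delort~\cite{BD} and to Berti, Maspero
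and Murgante~\cite{BMM}. We take two ideas from \cite{BD}: reversibility
removes the resonant terms, and a sufficiently smoothing remainder
absorbs the derivatives lost to small divisors. The differential
structure goes back to Wu~\cite{Wu}, and modified energies in
holomorphic coordinates to Hunter, Ifrim and Tataru~\cite{HIT}.
The passage from derivative bounds to measure estimates follows the
usual scheme~\cite{Russmann,DS}. We use the spectral coordinates, the
comparison operator and the highest Stokes harmonics of \cite{HC}.
Highest harmonics also determine the unstable isolas in finite
depth~\cite{BCMV}.

\paragraph{Organization.}
The results are stated in Section~\ref{sec:results}.
Section~\ref{sec:pencil} reduces the spectral problem to a scalar
pencil and finds its first poles. Section~\ref{sec:independence} proves
the independence of the frequencies. Section~\ref{sec:divisors}
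derives the Diophantine conditions, and Section~\ref{sec:energy}
proves nonlinear stability. The appendices contain the $p$-adic
analysis of the Stokes expansion and the high-frequency resolvent
bounds.

\paragraph{Notation.}
Functions are $2\pi$-periodic, $\av f$ is the mean, and
$D=-i\partial_y$. A subscript indicates another coordinate. For a
number $n$, $\av n=(1+|n|^2)^{1/2}$. The Hilbert transform $\mathcal H$
has symbol $-i\operatorname{sign}n$. The projection on negative indices
is $P_-$, and $Pf=P_-f+\frac12\av f$. We write $\Z_p\subset\Q_p$ for
the $p$-adic integers and numbers. For formal series, $O(\ep^n)$ means
divisibility by $\ep^n$. Multiplicities are algebraic. Exponentials are
written $\ee^x$, to distinguish them from the amplitude $e$.

\subsection{Physical model and conventions}
The flow is two-dimensional and irrotational. Gravity equals one, the
depth is infinite, and there is no surface tension. Let $Z(t,y)$ be the
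boundary value of the conformal map from the lower half-plane onto the
fluid. Put $q=1/Z_y$, and let $\bar R$ be the fluid velocity at $Z$.
Both components of $U=(q-1,R)$ have only negative Fourier indices.
The water-wave equations are~\cite{HIT}
\begin{equation}\label{eq:ww}
\begin{gathered}
 q_t+\mathfrak b q_y=\mathfrak b_yq-q^2\bar R_y,\qquad
 R_t+\mathfrak bR_y=i(1-\mathfrak aq),\\
 \mathfrak b=2\Re P(R\bar q),\qquad
 \mathfrak a=1+2\Im P(R\bar R_y).
\end{gathered}
\end{equation}
They preserve the condition on the indices. Adding a real constant to
$\mathfrak b$ only translates $y$. If $R=\sum_{m\ge1}R_m\ee^{-imy}$, then
\begin{equation}\label{eq:taylor}
 \mathfrak a=1+\sum_{m,n\ge1}\min(m,n)R_m\bar R_n\ee^{i(n-m)y}
 =1+\sum_{l\ge1}\Bigl|\sum_{m\ge l}R_m\ee^{-imy}\Bigr|^2\ge1 .
\end{equation}
The phase space $\cH^s$ is the real Hilbert space of such pairs with
norm
\[
 \|U\|_s^2=\|q-1\|_{H^s}^2+\|R\|_{H^{s+1/2}}^2 .
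\]
The vector field commutes with translations and anticommutes with the
reversal $\rev f(y)=\overline{f(-y)}$.

We use the following consequence of \cite[Theorem~1]{HIT}, where the
first unknown is $1/q-1$. For integers $s\ge2$, system \eqref{eq:ww}
is locally well posed in $\cH^s$, with no smallness condition. A
solution continues, with its initial regularity, as long as $\|U\|_2$
and $\|1/q\|_{L^\infty}$ remain bounded.

\section{Independence and almost global stability}\label{sec:results}
\subsection{Stokes branches and normalized frequencies}
A Stokes wave of speed $c>0$ is given by an even real function $Y$
such that $Z=y+\mathcal HY+iY$ satisfies
\[
 (c^2-2Y)J=c^2,\qquad J=|Z'|^2,\qquad \Re Z'>0 .
\]
Its state $U=(q-1,c(1-q))$ gives the solution $U(y-ct)$. Small waves
are parametrized analytically by the coefficient $e$ of $\cos y$ in
$Y$~\cite[Section~2.1]{HC}. We put $\ep=e^2$.

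A \emph{Stokes branch} is a family $U_\alpha$ of such waves, indexed
by an open interval containing $0$, with two properties. The map
$\alpha\mapsto(c,Y)$ is real analytic into $\mathbb R\times H^s$ for
every $s$. Near $\alpha=0$ the family consists of the small waves,
with $e$ an analytic local coordinate vanishing at $0$. The small waves
themselves form a branch. So does the global curve of Buffoni, Dancer
and Toland~\cite{BDT,BT}, which approaches an extreme wave. Indeed, its
local analytic parametrizations define an analytic structure on the
parameter interval, and analyticity in $H^1$ passes to every $H^s$
through $\log Z'=-P_-\log(1-2Y/c^2)$.

As recalled in Section~\ref{sec:pencil}, the linearization in the
moving frame is represented by $iA$, where
\begin{equation}\label{eq:A}
 A=\begin{pmatrix}D\circ b&|D|\\ a&bD\end{pmatrix},\qquad
 b=\frac cJ,\qquad a=\frac{\mathfrak a}J .
\end{equation}
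This operator acts on $L^2$ with domain $H^1$ and has compact
resolvent. The wave is \emph{spectrally stable} if the spectrum of $A$
is real. The transport speed is $v=\av{1/b}^{-1}$. From now on an
\emph{eigenvalue} means an eigenvalue of $A/v$, unless another operator
is named. By reflection and conjugation, the eigenvalues are invariant
under $\beta\mapsto-\beta$ and $\beta\mapsto\bar\beta$.

A \emph{label} is a number $w=\pm\sqrt j$ with $j\ge1$ an integer and
$w\ne1$. The positive eigenvalues at $e=0$ are the numbers $w^2-w$.
They are double exactly when $w$ is an integer, the second label being
$1-w$. Section~\ref{sec:pencil} shows that each label has exactly one
eigenvalue branch, analytic in $\ep$, with
\begin{equation}\label{eq:branch}
 \beta_w=w^2-w-\tfrac12w\ep+O(\ep^2).
\end{equation}
For nonsquare $j$ the frequencies of \cite{HC} are
$\lambda_{j,\pm}=-v\beta_{\pm\sqrt j}$.

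\subsection{Independence and small divisors}
\begin{theorem}[Independence of the frequencies]\label{thm:independence}
The constant $1$ and the germs $\beta_w$ at $e=0$, with $w$ ranging over
all labels, are linearly independent over $\C$.
\end{theorem}

\begin{theorem}[Diophantine conditions]\label{thm:diophantine}
For almost every $\alpha$ on a Stokes branch, all nonzero eigenvalues
are simple and the following holds. For each $r$ there are
$\gamma,\tau>0$ such that
\begin{equation}\label{eq:diophantine}
 \Bigl|l+\sum_ic_i\beta_i\Bigr|\ge\gamma\,\bigl(\max_i\av{\beta_i}\bigr)^{-\tau}
\end{equation}
whenever $l$ and the $c_i$ are integers, $0<\sum|c_i|\le r$, and the
$\beta_i$ are nonzero eigenvalues that are distinct up to sign.
\end{theorem}

\subsection{Nonlinear stability}
Write $d_s(U,U_*)=\inf_\theta\|U-U_*(\cdot+\theta)\|_s$. We call $U_*$
\emph{almost globally stable} if for every $N$ there is $s_0$ with the
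following property. For each integer $s\ge s_0$ there are
$C,\delta_0>0$ such that, whenever $d_s(U(0),U_*)\le\delta\le\delta_0$,
the solution of \eqref{eq:ww} exists in $\cH^s$ for
$|t|\le\delta^{-N}$ and satisfies
\[
 d_s(U(t),U_*)\le C\delta\qquad(|t|\le\delta^{-N}).
\]

\begin{theorem}[Almost global stability]\label{thm:stability}
For almost every $\alpha$ on a Stokes branch, $U_\alpha$ is either
spectrally unstable or almost globally stable.
\end{theorem}

\begin{theorem}[Small waves]\label{thm:small}
For every $L$, the amplitudes $e\in(0,e_0)$ at which the Stokes wave
is not almost globally stable lie in a set of measure $O(e_0^L)$ as
$e_0\downarrow0$.
\end{theorem}

The index $s_0$ and the constants depend on the wave, and the proof
gives no effective values for them. We do not determine which waves of
large amplitude are spectrally stable.

\section{The scalar pencil and the Stokes coefficients}\label{sec:pencil}
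\subsection{Reduction to one equation}
In \cite[Section~3.1]{HC} a perturbation is described by its conformal
surface density $\xi$ and its Eulerian potential $\phi$. The
linearization is similar to $iA$, restricted to $\av\xi=0$ and with
$\phi$ taken modulo constants. The two omitted directions only add two
to the multiplicity of zero~\cite[Proposition~3.1]{HC}. This derivation
does not use smallness. The coefficient $a$ is given there as
$(1+b\Im R')/\Re Z'$. It agrees with \eqref{eq:A} by the imaginary
part of the steady equation $-bR'=i(1-\mathfrak aq)$; note that
$\mathfrak b=c-b$ on the wave.

To pass to the variables of \eqref{eq:ww}, take $f,g$ with nonpositive
indices such that $\Im f=\xi/J$, $\Re\av f=0$ and $\Re g=\phi$. The
variations of $Z$, $q$ and $R$ are $fZ'$, $fq'-f'q$ and $qg'+fR'$.
The last two determine $f$ and $g$ up to the constants fixed by the
constraints. This identifies the constrained pairs in $H^{s+1}$ with
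the pairs in $H^s$ having negative indices, and it conjugates the two
linearizations. The vectors $\partial_yU_\alpha$ and
$\partial_\alpha U_\alpha$ lie in the generalized kernel. They are
respectively odd and even under $\rev$. When both are nonzero, zero
thus has multiplicity at least four for $A$. At $e=0$ its multiplicity
is four, so it is exactly four for small $e$.

Introduce the coordinate $z=F(y)$, with $F$ odd, and two coefficients:
\[
 F'=\frac vb=\frac J{\av J},\qquad
 k=\frac{vc}{\mathfrak a},\qquad E=\ee^{i(F-y)} .
\]
Thus $D_z=(b/v)D$. Eliminating $\xi$ from the eigenvalue equation gives
the pencil
\begin{equation}\label{eq:pencil}
 \cL(\beta)=(D_z-\beta)k(D_z-\beta)-G,\qquad
 G=\frac bv|D|=D_z+\frac{2b}v|D|P_- .
\end{equation}
Let $\widehat k$ denote the Fourier coefficients in $z$, and put
$E_{ln}=\av{E^n\ee^{i(n-l)y}}$. These numbers are real. In the basis
$\ee^{inz}$ the pencil is the symmetric matrix
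\begin{equation}\label{eq:matrix}
 \cL_{mn}=(m-\beta)(n-\beta)\widehat k(m-n)-n\delta_{mn}
          -2\sum_{l<0}|l|E_{lm}E_{ln}.
\end{equation}
The \emph{comparison pencil} $\cL_\to$ omits the last sum.

At $e=0$ the functions $Y,J,q,k,E$ expand as power series in
\[
 \rho=e\,\ee^{-iy},\qquad \sigma=e\,\ee^{iy},\qquad \rho\sigma=\ep,
\]
with rational coefficients~\cite[Section~3.2]{HC}. The same holds in
$z$, where we use the same letters. The monomial $\rho^m\sigma^n$ has
\emph{bidegree} $(m,n)$ and index $n-m$. We regard a matrix entry
$M_{mn}$ as the series $M_{mn}\ee^{i(m-n)z}$. In particular
$E_{ln}=O(e^{|l-n|})$. We also recall
\[
 c=1+\tfrac12\ep+O(\ep^2),\qquad v=1-\tfrac12\ep+O(\ep^2),\qquad
 k=1-\ep+O(e^3).
\]

By \cite[Lemmas~4.1 and~4.2]{HC}, $A/v$ is similar for small $e$ to
\begin{equation}\label{eq:bounded}
 \begin{pmatrix}D_z&G\\ 1/k&D_z\end{pmatrix}=A_0+\ep A_1+O(e^3),
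\end{equation}
where the perturbation of $A_0$ is analytic in $e$ and bounded on
$L^2$. Between positive indices the last sum in \eqref{eq:matrix} is
$O(e^4)$. There $A_1$ is the constant matrix
$\bigl(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\bigr)$. Its
compression to a positive flat eigenspace is diagonal, with entry
$-w/2$ for the label $w$. At a double eigenvalue the two entries are
distinct. The spectrum is even in $e$, by translation through $\pi$.
This proves \eqref{eq:branch}.

\subsection{The highest harmonics of the pencil}
The harmonic of index $h\ne0$ in $k$ vanishes at degree
$|h|$~\cite[Lemma~4.5]{HC}. We need the next degree.

\begin{lemma}\label{lem:highest}
The quotient $(1-k)/\ep$ is a power series in $\rho,\sigma$. In the
coordinate $z$ it equals $\exp\sigma$ at $\rho=0$. Hence
\[
 \widehat k(h)=-\frac{e^{|h|+2}}{|h|!}\,(1+O(\ep))\qquad(h\ne0).
\]
\end{lemma}
\begin{proof}
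Work first in $y$ and let $T=2Y|_{\rho=0}$. By \cite[Lemma~4.5]{HC}
and its proof, $T=\sigma\exp T$, and at $\rho=0$ we have $\bar q=1-T$
and $E=\exp T$. Write $q=1+\sum_{m\ge1}q_m(\ep)\rho^m$, so that
$q_1=-1$. Formula \eqref{eq:taylor} with $R=c(1-q)$ gives
\begin{equation}\label{eq:a-series}
 \frac{\mathfrak a-1}\ep
 =c^2\sum_{m,n\ge1}\min(m,n)\,q_mq_n\,\rho^{m-1}\sigma^{n-1}.
\end{equation}
At $\rho=0$ this equals $T/\sigma=\exp T$. So does
$(1-k)/\ep=(\mathfrak a-vc)/(\ep\mathfrak a)$, since $vc=1+O(\ep^2)$.
Finally, the variable $e\,\ee^{iz}=\sigma E$ equals $T$ at $\rho=0$.
\end{proof}

\subsection{Paths and the first pole}
For a label $w$ put
\[
 j=w^2,\qquad w'=1-w,\qquad j'=w'^2,\qquad \beta^\flat=w^2-w .
\]
At $e=0$ and $\beta=\beta^\flat$ the matrix \eqref{eq:matrix} is
diagonal, with entries $d_n=(n-\beta^\flat)^2-|n|$. For $n=j+l\ge0$,
\begin{equation}\label{eq:d}
 d_n=(n-j)(n-j')=l(l+2w-1).
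\end{equation}
Take a finite set of indices containing the zeros of $d_n$. The Schur
complement of $\cL$ on this set is analytic near $(\beta^\flat,0)$,
and its determinant vanishes at $\beta_w$. The Neumann series expresses
its $(m,n)$ entry as $\cL_{mn}$ plus a sum over paths from $n$ to $m$
through indices outside the set. Each step contributes an entry of
$\cL-\operatorname{diag}(d)$, and each intermediate index $n'$ a factor
$-1/d_{n'}$. A step of length $h\ne0$ through $k$ has degree at least
$|h|+2$ in $e$. We regard a step through the last sum of
\eqref{eq:matrix} as passing through the negative index $l$. The degree
of a path is at least the distance it travels.

The path expansion of $\cL_\to$ makes sense for any $w\notin\frac12\Z$
in a field of characteristic zero. One uses the indices $w^2+l$,
$l\in\Z$, and formula \eqref{eq:d} for all $l$. This defines a series
$\beta_\to(w)\in\Q(w)[[\ep]]$.

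\begin{lemma}[The first pole]\label{lem:pole}
Let $\beta$ be either $\beta_\to(w)$, or $\beta_w$ for an irrational
label. Let $h\ge1$, and take a discrete valuation with these properties.
The number $2w$ is a unit. The coefficients of $\widehat k$ and of the
$E_{ln}$ are integral in bidegrees up to $(h+2,h+2)$. The number
$d_{j+l}$ is a unit for $0<|l|<h$, and in the second case for all $l<0$
as well. Then the coefficients of $\ep^n$ in $\beta$ are integral for
$n<h+2$, and that of $\ep^{h+2}$ is
\begin{equation}\label{eq:pole}
 -\sum_{l=\pm h}\frac{w(w+l)^2}{2(h!)^2\,d_{j+l}}+\text{an integral element}.
\end{equation}
\end{lemma}
\begin{proof}
The Schur complement on $\{j\}$ is a series in $\beta-\beta^\flat$ and
$\ep$, in which $\beta-\beta^\flat$ has coefficient $-2w$. A closed
path of degree $2n$ uses only bidegrees up to $(n,n)$. A path from $j$
to $j+l$ through $k$ alone has degree at least $|l|+2$, with equality
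only if it makes a single jump. In the second case, for $l>0$, a path
through a negative index has degree at least $l+2j+2$. Thus no closed
path of degree less than $2h+4$ meets a nonunit divisor. At degree
$2h+4$ and $\beta=\beta^\flat$, only the direct paths to $j\pm h$ and
back can do so. By Lemma~\ref{lem:highest} they contribute
$-w^2(w+l)^2\ep^{h+2}/((h!)^2d_{j+l})$. Solving recursively for $\beta$
gives the result.
\end{proof}

\section{Linear independence of the frequencies}\label{sec:independence}
\subsection{The choice of primes}
Fix a finite set of labels. For each label the number
$1-4\beta^\flat$ is negative, and so is its conjugate over $\Q$, because
$w^2-w\ge2-\sqrt2$. Take a finite Galois extension of $\Q$ in $\C$ that
contains these labels and the numbers $\sqrt{1-4\beta^\flat}$. By
Chebotarev's theorem~\cite[Theorem~VII.13.4]{Neukirch}, infinitely many
of its primes have complex conjugation as Frobenius element. Such a
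prime embeds the real field generated by the labels in $\Q_p$. For
large $p$ it makes every $1-4\beta^\flat$ a quadratic nonresidue. This
number is the discriminant of $(n-\beta^\flat)^2+n$ as a polynomial in
$n$. Therefore
\begin{equation}\label{eq:negative}
 d_n\text{ is a $p$-adic unit for every }n<0 .
\end{equation}
Until Section~\ref{sec:transcendental}, $p$ runs through the large
primes of this kind. The letter $C$ denotes positive integers that are
independent of $p$ and may change from line to line. Each fixed nonzero
element of the field of the labels is a unit for large $p$.

Let $\Sigma$ be a finite set of integers. A \emph{$\Sigma$-denominator}
is a series $\Delta\in\Z_p[[\ep]]$ such that
\[
 \Delta\equiv\text{unit}\cdot\prod_{i=1}^n(p-a_i\ep)
 \pmod{(p,\ep)^{n+1}},\qquad a_i\in\Sigma,\quad n\le C .
\]
A series $f\in\Q_p[[\rho,\sigma]]$ is \emph{$\Sigma$-regular} if $f$ is
integral modulo $(\rho^{p-C},\sigma^{p-C})$, and $\Delta f$ is integral
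modulo $(\rho^{2p-C},\sigma^{2p-C})$ for some $\Sigma$-denominator.
The cube of the first ideal lies in the second. Hence products of any
number of regular series with a common $C$ and $\Delta$ are regular,
with $2C$ and $\Delta^2$. Regularity is therefore preserved by Neumann
series, and by inversion when the constant term is a unit. It is also
preserved by division by $\ep$, when that is possible.

We also need a leading term. Put
\[
 x=\ep/p,\qquad \eta=\sigma^p/p,\qquad p'=\lfloor p/3\rfloor .
\]
Write $f\simeq g$ if $f/g\in1+p\Z_p[[x]]+O(x^{p'})$. Let $\cK$ be the
subring of $\Q_p[[\rho,\sigma]]/(\rho^p,\sigma^{2p})$ generated over
$\Z_p$ by $\rho,\sigma,x,\eta$. It is spanned over $\Z_p[[x]]$ by the
$\rho^l$, the $\sigma^l$ with $l<p$, and the $\eta\sigma^l$.

\begin{lemma}\label{lem:padic}
The entries $\widehat k(h)$ and $E_{ln}$ are $\{0,1\}$-regular, with a
common $C$ and $\Delta$. The series $(1-k)/\ep$ in $z$, and all the
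$E_{ln}$, belong to $\cK$. Moreover
\[
 \widehat k(h)\simeq-\frac{e^{h+2}}{h!}\quad(1\le h\le p-2),\qquad
 \widehat k(h)\simeq-\frac{e^{h+2}}{(1-x)\,h!}\quad(p\le h<p+p').
\]
\end{lemma}
The proof is in Appendix~\ref{app:padic}.

\subsection{Square indices}
\begin{proposition}\label{prop:square}
Let $w$ be an integer label. Then $\beta_w$ is $\{0,1,w'\}$-regular.
It is not $\Sigma$-regular if $w'\notin\Sigma$.
\end{proposition}
\begin{proof}
Since $w'\notin\{0,1\}$, we may assume that $\Sigma\supset\{0,1\}$.
Note that $j-j'=w-w'$, and put $h_0=|w-w'|\ge3$.

\emph{Reduction to four indices.}
Delete the indices $n\ge2p$. This changes the Schur complement on
$\{j,j'\}$ by $O(\ep^{2p-C})$. By \eqref{eq:d} and \eqref{eq:negative},
the remaining $d_n$ are units except at $j,j',j+p,j'+p$. Let $S$ be the
Schur complement on these four indices, evaluated at a trial series
\[
 \beta=\beta^\flat-\tfrac12w\ep+\ep^2\zeta .
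\]
If $\beta$ is $\Sigma$-regular, so are the entries of $S$. The path
expansion gives $S_{mn}=O(e^{|m-n|+2})$ for $m\ne n$, and
\[
 S_{nn}=d_n+\ep(n-\beta^\flat)\bigl(w-(n-\beta^\flat)\bigr)+O(\ep^2).
\]
In particular $S_{j'j'}/\ep$ has the unit constant term $w'(w-w')$.
Eliminating $j'$ therefore preserves regularity. Call the resulting
symmetric matrix $M$, and rename its indices $j,j+p,j'+p$ as $0,1,2$.
Put $\Delta_*=M_{11}M_{22}-M_{12}^2$ and
\[
 \mathfrak s=M_{00}
 -\frac{M_{22}M_{01}^2-2M_{12}M_{01}M_{02}+M_{11}M_{02}^2}{\Delta_*}.
\]
The numerator is $O(\ep^{p-C})$. At $\beta=\beta_w$ we have
$\mathfrak s=O(\ep^{2p-C})$, and hence $M_{00}=O(\ep^{p-C})$. If
$\zeta$ is integral modulo $\ep^{p-C}$, so is $\Delta_*$, and its
truncation satisfies
\begin{equation}\label{eq:Dstar}
 \Delta_*\equiv-(w-w')^2\,p\,(p-w'\ep)\pmod{(p,\ep)^3}.
\end{equation}

\emph{Regularity.}
Modulo $\ep^{p-C}$, the quotient $\mathfrak s/\ep^2$ equals
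$M_{00}/\ep^2$. This is a series in $\ep$ with coefficients in
$\Z_p[\zeta]$, and its constant term is $-2w\zeta$ plus a number. So
the series $\zeta$ of $\beta_w$ agrees modulo $\ep^{p-C}$ with an
integral polynomial $\zeta_0$. By \eqref{eq:Dstar},
$\mathfrak s(\zeta_0)$ is $\{0,1,w'\}$-regular. It is also
$O(\ep^{p-C})$. Taylor's formula gives
\[
 \zeta=\zeta_0-\mathfrak s(\zeta_0)/\partial_\zeta\mathfrak s(\zeta_0)
       +O(\ep^{2p-C}).
\]
Here $\partial_\zeta\mathfrak s/\ep^2$ is needed only modulo
$\ep^{p-C}$, where it is an integral unit. This proves the first
assertion.

\emph{The coupling at the collision.}
From now on $\beta=\beta_w$. We claim that, for $m>n$ among the four
indices,
\begin{equation}\label{eq:S-leading}
 S_{mn}\simeq(m-\beta^\flat)(n-\beta^\flat)\,\widehat k(m-n).
\end{equation}
By Lemma~\ref{lem:padic} it suffices to show that all other
contributions lie in $\ep^2\cK$; we may truncate $\beta$ at order
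$p-C$ for this purpose. A path with at least two steps through $k$
carries the factor $\ep^2$. A path through an index $l<0$ splits there
into elements of $\cK$ of indices $l-n$ and $m-l$. It contributes
$\ep^{n-l}\sigma^{m-n}$ times an element of $\Z_p[[x]]$, divided by $p$
if $m-l\ge p$. We always have $n-l\ge2$. If $m-n<p\le m-l$, then
$m-n\le p-3$ and so $n-l\ge3$. This proves \eqref{eq:S-leading}.

The factors $n-\beta^\flat$ are congruent to $w$ at $j,j+p$ and to $w'$
at $j',j'+p$. With $\gamma=e^{h_0}/h_0!$ we obtain
\[
 S_{j'j'}\simeq w'(w-w')\ep,\qquad M_{11}\simeq(w-w')p,\qquad
 M_{12}\simeq-ww'\ep\gamma .
\]
Put $\Gamma=M_{11}M_{02}-M_{12}M_{01}$ and $h=p+j'-j$.

If $w>0$, then $h=p-h_0$. The passage through $j'$ changes
$S_{j,j'+p}$ by an element of $e^{h+2}\ep^{h_0}p^{-1}\Z_p[[x]]$, and
$M_{12}M_{01}$ is smaller still. Hence
\[
 \Gamma\simeq-ww'(w-w')\,p\,e^{h+2}/h! .
\]

If $w<0$, then $h=p+h_0$ and $h!\simeq p!\,h_0!$. Put
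$\vartheta=e^{p+2}/((1-x)p!)$. The passage through $j'$ does not affect
the leading term of $M_{01}$, but it does affect that of $M_{02}$:
\[
 M_{01}\simeq-w^2\vartheta,\qquad
 M_{02}\simeq-ww'\gamma\vartheta\Bigl(1+\frac{w'}{w-w'}\Bigr)
       =-\frac{w^2w'}{w-w'}\gamma\vartheta .
\]
Hence
\[
 \Gamma\simeq-w^2w'\gamma\vartheta\,p\,(1+wx).
\]
In the two cases $\Gamma/e^h$ is thus $\simeq$ to a unit constant times
\begin{equation}\label{eq:Gamma}
 p^2x\qquad\text{or}\qquad p\,x\,\frac{1+wx}{1-x}.
\end{equation}

\emph{Evaluation at the collision.}
Suppose that $\beta_w$ is $\Sigma$-regular and $w'\notin\Sigma$. By
\eqref{eq:Dstar} and Hensel's lemma, the truncation of $\Delta_*$
modulo $\ep^{p'}$ has a root $\ep_0=px_0$ with $x_0\equiv1/w'\pmod p$.
Every $\Sigma$-denominator has valuation at most $C$ at $\ep_0$. If
$\Delta f\equiv g\pmod{\ep^{p'}}$, with $\Delta$ such a denominator and
$g\in\Z_p[\ep]$, set $f(\ep_0)=g(\ep_0)/\Delta(\ep_0)$. This value is
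well defined modulo $p^{p'-C}$, and it respects sums and products to
that accuracy. As $\Delta$ is a power of $p$ times a unit of
$\Z_p[[x]]$ whose value at $x_0$ is a unit, the relation $\simeq$ gives
the leading $p$-adic term of the value.

Multiplying the equation for $\mathfrak s$ by $M_{11}\Delta_*$ gives
\[
 \Delta_*\,(M_{11}M_{00}-M_{01}^2)=\Gamma^2+O(\ep^{2p-C}).
\]
The bracket and $\Gamma^2$ are $\Sigma$-regular and $O(\ep^{p-C})$.
Divide by $\ep^{p-C}$ and evaluate at $\ep_0$. The left side has
valuation at least $p'-C$. The right side has valuation at most $C$ by
\eqref{eq:Gamma}, since $x_0$, $1-x_0\equiv-w/w'$ and
$1+wx_0\equiv1/w'$ are units. This is impossible for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
Suppose that $\sum_wc_w\beta_w$ is constant, where the sum is finite
and nonempty and all $c_w\ne0$. The Taylor coefficients lie in the
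field generated by the labels, so we may take the $c_w$ in that field.
They are units for large $p$.

For an irrational label let $h_w\in(0,p)$ satisfy
$h_w\equiv1-2w\pmod p$. These integers are distinct for large $p$.
Both $h_w$ and $p-h_w$ tend to infinity, since $l+2w-1\ne0$ for every
fixed integer $l$. Suppose that irrational labels occur, and let
$h=h_w$ be the least of these integers. By \eqref{eq:d},
\eqref{eq:negative} and Lemma~\ref{lem:padic}, Lemma~\ref{lem:pole}
applies with this $h$ to each irrational label. The coefficient of
$\ep^{h+2}$ is integral for all of them except $w$. For $w$ it is not,
since $p$ divides $d_{j+h}$ and $w+h\equiv1-w$ is a unit. For integer
labels it is integral by Proposition~\ref{prop:square}, because
$h+2<p-C$. This contradicts the relation.

Thus all labels are integers. Choose one of them, $w$. The relation
makes $\beta_w$ regular for the set consisting of $0$, $1$ and the
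numbers $1-\tilde w$, where $\tilde w$ runs through the other labels.
This contradicts Proposition~\ref{prop:square}.
\end{proof}

\subsection{Transcendental labels}\label{sec:transcendental}
The next lemma will be applied to sequences of labels tending to
infinity.

\begin{lemma}\label{lem:function-field}
Let $\mathbb K\supset\C$ be a field. Let $w_1,\dots,w_r\in\mathbb K$,
$r\ge1$, be distinct and each transcendental over $\C$, and let
$c_i\in\C\setminus\{0\}$. Then $\sum c_i\beta_\to(w_i)$ is not a finite
$\mathbb K$-linear combination of elements of $\C[[\ep]]$.
\end{lemma}
\begin{proof}
Suppose it is. The $w_i$ and the coefficients of the combination
generate a field with a finite transcendence basis containing $w_1$.
Take as constants the algebraic closure of the field generated over
$\C$ by the other basis elements. All our quantities become rational
functions on a smooth projective curve, and $w_1$ is nonconstant. A
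constant $w_i$ is not a half-integer.

Fix a large integer $H$ and remove the following finite set of points:
the poles of the coefficients and of the $w_i$; the points where some
$2w_i-1$ is an integer of modulus at most $H$; and the zeros of those
functions $w_i-w_m$ and $w_i+w_m-1$ that do not vanish identically.
At some remaining point, $2w_1-1$ is an integer. Let $h>H$ be the least
modulus of the integers among the values of the $2w_i-1$ at this point.
It is attained either by one index, or by two indices $i,m$ with
$w_i+w_m=1$ identically.

Apply Lemma~\ref{lem:pole} to the valuation at this point. The
coefficient of $\ep^{h+2}$ in the sum must be integral. With one index,
\eqref{eq:pole} has a pole. With two, let $l=\pm h$ be the value of
$1-2w_i$. The two singular terms have the same denominator
$l(l+2w_i-1)$. Up to a nonzero constant, their numerators add at the
point to
\[
 w_iw_m(c_iw_m+c_mw_i)=\tfrac18(1-l^2)\bigl(c_i(1+l)+c_m(1-l)\bigr).
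\]
This is nonzero when $H$ is large, so there is again a pole.
\end{proof}

\section{Small divisors along the branch}\label{sec:divisors}
In this section $\alpha$ ranges over a compact interval containing $0$.

\subsection{Large eigenvalues}
If $(D_z-\beta)\phi=\chi\phi$, the equation $\cL_\to\phi=0$ becomes
\begin{equation}\label{eq:riccati}
 k\chi^2+D_z(k\chi)-\chi=\beta .
\end{equation}
For $\beta=\lambda^2$ it has a unique formal solution
$\chi(\lambda)=k^{-1/2}\lambda+\chi_0+\chi_1\lambda^{-1}+\cdots$. The
$\chi_n$ are differential polynomials in $k^{\pm1/2}$. They are fixed by
$\rev$ and so have real means. Solving
$\lambda^2+\av{\chi(\lambda)}_z=w^2$ for $\lambda=w+O(1)$ gives the
formal series
\begin{equation}\label{eq:B}
 \lambda^2=w^2+\sum_{n\ge-1}m_n(\alpha)w^{-n},\qquad
 m_{-1}=-\av{k^{-1/2}}_z=-1-\tfrac12\ep+O(\ep^2).
\end{equation}
The $m_n$ are real analytic on the whole branch. By Borel's lemma we
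choose real functions $B(w,\alpha)$, smooth in $\alpha$, which have the
asymptotic expansion \eqref{eq:B} together with all $\alpha$-derivatives.

\begin{lemma}\label{lem:resolvent}
Put $d(\beta)=\min(1,\inf_w|\beta-B(w,\alpha)|)$, the infimum being over
the labels. For each $K$ there is $C$, independent of $\alpha$, such
that
\[
 \|(A/v-\beta)^{-1}\|_{L^2\to H^1}\le|\beta|^C\quad\text{if}\quad
 \Re\beta\ge0,\quad|\beta|\ge C,\quad d(\beta)\ge|\beta|^{-K}.
\]
A circle of radius at most one contained in this set encloses as many
eigenvalues as points $B(w,\alpha)$, both counted with multiplicity.
\end{lemma}

\begin{lemma}\label{lem:match}
Expanding \eqref{eq:B} at $e=0$, and expanding each coefficient of
$\beta_\to(w)$ at $w=\infty$, give the same double series.
\end{lemma}
Both lemmas are proved in Appendix~\ref{app:resolvent}.

\begin{lemma}\label{lem:continuation}
Outside a countable set of parameters, the following holds. The vectors
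$\partial_yU_\alpha$ and $\partial_\alpha U_\alpha$ are nonzero, zero
has multiplicity four, and the other eigenvalues are simple. If
$\beta_1,\dots,\beta_r$ are nonzero eigenvalues, distinct up to sign,
then the germs $1,\beta_1,\dots,\beta_r$ at $\alpha$ are linearly
independent.
\end{lemma}
\begin{proof}
The first assertion follows from analyticity. Near a real parameter,
the eigenvalues inside a circle free of spectrum are the roots of a
monic polynomial with holomorphic coefficients~\cite[Chapter~VII]{Kato}.
Away from isolated parameters they are holomorphic and have constant
multiplicities. They can be continued past those parameters along small
upper half-circles.

An eigenvalue continued in this way cannot escape to infinity. Indeed,
an interval $[n,n+1]$ contains a bounded number of points $B(w,\alpha)$,
and these move with speed $O(\sqrt n)$. By Lemma~\ref{lem:resolvent},
for each $\alpha_0$ and large $n$, some circle about zero with radius in
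$[n,n+1]$ stays free of spectrum for $|\alpha-\alpha_0|\le cn^{-1/2}$.
Passing from modulus $n$ to modulus $n+1$ therefore takes a parameter
length at least $cn^{-1/2}$. These lengths are not summable.

Hence any finite family of eigenvalue germs continues to $\alpha=0$
along a common path. Multiplicities and linear relations are preserved,
and distinct germs remain distinct. Near $\alpha=0$ the germs are zero,
with multiplicity four, and the simple germs $\pm\beta_w$. Now apply
Theorem~\ref{thm:independence}.
\end{proof}

We use the standard sublevel estimate for a real function on an
interval:
\begin{equation}\label{eq:sublevel}
 |f^{(n)}|\ge\lambda\quad\Longrightarrow\quad
 \meas\{|f|\le\theta\}\le C_n(\theta/\lambda)^{1/n}\qquad(n\ge1).
\end{equation}

\begin{lemma}\label{lem:separation}
For each $L$ there is $\tau_0$ with the following property. For large
$w_*$, outside a set of parameters of measure $O(w_*^{-L})$,
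\begin{equation}\label{eq:separation}
 |B(w,\alpha)-B(\tilde w,\alpha)|\ge|w|^{-\tau_0}
 \quad\text{for all labels }\tilde w\ne w\text{ with }|w|\ge w_* .
\end{equation}
\end{lemma}
\begin{proof}
The difference has modulus at least $1/2$ unless $w$ and $\tilde w$ have
opposite signs and $|w^2-\tilde w^2|\le C|w|$. There are $O(|w|)$ such
labels $\tilde w$. For them the $n$th derivative of the difference is
$(w-\tilde w)m_{-1}^{(n)}+O(1)$ when $n\ge1$. The function $m_{-1}$ is
analytic and nonconstant. So the interval splits into finitely many
pieces, on each of which one of its derivatives of order $1\le n\le n_1$
is bounded away from zero. By \eqref{eq:sublevel} the excluded measure
is at most $C\sum_{|w|\ge w_*}|w|^{1-\tau_0/n_1}\le Cw_*^{3-\tau_0/n_1}$.
\end{proof}

Fix the exponent $\tau_0$ for $L=1$. Call $\alpha_*$ \emph{separated} if
it satisfies the conclusions of Lemma~\ref{lem:continuation}, and
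\eqref{eq:separation} for some $w_*$. Almost every parameter is
separated. At such a parameter, Lemma~\ref{lem:resolvent} shows that
the disc of radius $|w|^{-\tau_0}/2$ about $B(w,\alpha_*)$ contains
exactly one eigenvalue when $|w|$ is large. This eigenvalue is real, by
symmetry. We call it $\beta(w,\alpha_*)$. All large eigenvalues arise in
this way, up to sign. Outside these discs, their reflections, and small
discs about the other eigenvalues, the resolvent is polynomially
bounded.

By a Neumann series, $\beta(w,\cdot)$ is holomorphic for
$|\alpha-\alpha_*|\le|w|^{-C}$ and stays in its disc. Each of its
derivatives is therefore polynomially bounded on half that range. For
real $\alpha$ in it, Lemma~\ref{lem:resolvent} gives
$\beta(w,\alpha)-B(w,\alpha)=O(|w|^{-K})$ for every $K$. Interpolation
between these two bounds gives
\begin{equation}\label{eq:derivatives}
 \partial_\alpha^n\bigl(\beta(w,\cdot)-B(w,\cdot)\bigr)(\alpha_*)
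 =O(|w|^{-K})\qquad\text{for all }n,K .
\end{equation}

\subsection{Transversality and measure}
Fix $r$. A \emph{combination} is a germ $\Omega=l+\sum c_i\beta_i$ of
the kind in Theorem~\ref{thm:diophantine}, with all $c_i\ne0$. Its
\emph{height} is $\max(2,\max_i|\beta_i|)$.

\begin{proposition}\label{prop:transversal}
For each separated $\alpha_*$ there is $M$ such that every combination
of height at most $\Lambda$ satisfies
$\max_{1\le n\le M}|\partial_\alpha^n\Omega(\alpha_*)|\ge\Lambda^{-M}$.
\end{proposition}
\begin{proof}
Otherwise there is a sequence of combinations violating the bound with
$M\to\infty$. We may assume that $\Re\beta_i\ge0$. After passing to a
subsequence, the $c_i$ are fixed, and each $\beta_i$ is either fixed or
of the form $\beta(w_i,\cdot)$ with $|w_i|\to\infty$. Let $\Phi$ be the
sum of the fixed terms $c_i\beta_i$. If all terms are fixed, then $\Phi$
is constant, contrary to Lemma~\ref{lem:continuation}.

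So let $w_*=\min|w_i|\to\infty$. After passing to a further subsequence,
each ratio $\log|w_i|/\log w_*$ is bounded or tends to infinity. Let
$I\ne\emptyset$ be the set of $i$ of the first kind, and let $\mathcal V$
be the span of $1,m_{-1},m_0$. By \eqref{eq:B} and
\eqref{eq:derivatives}, for every $K\ge0$ the germ
\begin{equation}\label{eq:approx}
 \Phi+\sum_{n=1}^Km_n\sum_{i\in I}c_iw_i^{-n}
\end{equation}
differs from an element of $\mathcal V$ by a germ all of whose
derivatives of positive order at $\alpha_*$ are $O(w_*^{-K-1})$. These
germs lie in a fixed finite-dimensional space. On that space, finitely
many such derivatives define a norm modulo constants. So the distance
from \eqref{eq:approx} to $\mathcal V$ is $O(w_*^{-K-1})$. The case
$K=0$ gives $\Phi\in\mathcal V$, and we may drop $\Phi$.

The remaining functions are analytic on the whole branch. Let $\ell$ be
a finite rational combination of Taylor coefficients at $\ep=0$ that
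vanishes on $\mathcal V$. By Lemma~\ref{lem:match}, the rational
function $f_\ell(w)=\ell(\beta_\to(w))$ has the expansion
$\sum_{n\ge1}\ell(m_n)w^{-n}$ at infinity. Applying $\ell$ to
\eqref{eq:approx} gives
\[
 \sum_{i\in I}c_if_\ell(w_i)=O(w_*^{-K})\qquad\text{for every }K .
\]
After clearing denominators, the left side is an algebraic integer of
degree at most $2^r$. Its conjugates are bounded by a fixed power of
$w_*$. Its norm is an integer and tends to zero, so the sum is
eventually zero.

Let $\mathbb K$ be an ultrapower of $\C$ along a nonprincipal
ultrafilter on the sequence. The sequences $w_i$, $i\in I$, define
distinct elements of $\mathbb K\setminus\C$, which are transcendental
over $\C$. Every $\ell$ as above annihilates
$\sum_{i\in I}c_i\beta_\to(w_i)\in\mathbb K[[\ep]]$. The series
$1,m_{-1},m_0$ have rational coefficients by Lemma~\ref{lem:match}.
Hence this sum lies in their $\mathbb K$-span, contrary to
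Lemma~\ref{lem:function-field}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diophantine}]
Fix $r$. Let $\mathcal T_M$ be the set of separated parameters
$\alpha_*$ with the following properties for all $\Lambda\ge2$.
\begin{itemize}
\item At most $\Lambda^M$ nonzero eigenvalues have modulus at most
$\Lambda+1$. They extend holomorphically to
$|\alpha-\alpha_*|\le\Lambda^{-M}$ and move there by at most one. For
real $\alpha$ in this disc they include all nonzero eigenvalues of
modulus at most $\Lambda$.
\item Each combination of them has a derivative at $\alpha_*$, of order
between $1$ and $M$, with modulus at least $\Lambda^{-M}$.
\end{itemize}
By the resolvent bounds and Proposition~\ref{prop:transversal}, every
separated parameter lies in some $\mathcal T_M$.

Fix $M$ and take $\Lambda$ large. Cut the parameter interval into pieces
of length at most $\Lambda^{-M_1}$. In each piece that meets
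$\mathcal T_M$, choose one $\alpha_*\in\mathcal T_M$. If $M_1$ is large
in terms of $M$, Cauchy's estimate shows that the real or imaginary
part of the derivative above has modulus at least $\Lambda^{-M}/4$ on
the whole piece. By \eqref{eq:sublevel}, for $\tau>M$ the set where
$|\Omega|\le\Lambda^{-\tau}$ has measure $O(\Lambda^{1-\tau/M})$ in that
piece. Only $|l|\le C\Lambda$ matters. The numbers of pieces and of
combinations are thus bounded by a power of $\Lambda$ independent of
$\tau$. Choose $\tau$ so that the total measure is $O(1/\Lambda)$. The
Borel--Cantelli lemma along dyadic $\Lambda$ gives
\eqref{eq:diophantine} almost everywhere in $\mathcal T_M$. Finally take
the union of the null sets over $M$, $r$ and an exhausting sequence of
compact intervals.
\end{proof}

\subsection{Spectral stability of most small waves}
\begin{proposition}\label{prop:small}
For every $L$, the spectrally unstable amplitudes in $(0,e_0)$ have
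measure $O(e_0^L)$.
\end{proposition}
\begin{proof}
Take $\alpha=e$ and $w_*=e_0^{-\theta}$, with a small fixed $\theta>0$.
By Lemma~\ref{lem:separation}, applied with $L/\theta$ in place of $L$,
\eqref{eq:separation} holds outside a set of measure $O(e_0^L)$. Then
all eigenvalues of modulus at least $2w_*^2$ are real, by
Lemma~\ref{lem:resolvent} and conjugation symmetry.

For the other eigenvalues we use \eqref{eq:bounded}. Distinct flat
eigenvalues of modulus at most $3w_*^2$ differ by at least $w_*^{-C}$,
since their differences are algebraic integers of degree at most four.
Outside disjoint discs of comparable radius about them, the explicit
$2\times2$ blocks give a flat resolvent of norm at most $w_*^C$.
For small $\theta$ and $e<e_0$, each disc thus keeps its number of
eigenvalues, and there are no others in this range. The disc about zero
contains only zero. A simple eigenvalue remains real. At a double
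eigenvalue, the Riesz projection reduces the operator to the matrix
\[
 \beta^\flat-\tfrac12\ep\operatorname{diag}(w,1-w)+O(w_*^Ce^3).
\]
For small $\theta$ its eigenvalues have different real parts. They are
not a conjugate pair, so both are real.
\end{proof}

\section{Modified energies and nonlinear stability}\label{sec:energy}
Fix a separated parameter at which the conclusion of
Theorem~\ref{thm:diophantine} holds and the wave $U_*$ is spectrally
stable. Fix also $N\ge1$.

\subsection{The reduced equation and its transport equation}
By the implicit function theorem, a state near the orbit of $U_*$ is a
translate of $U_*+u$, where $u$ is orthogonal to $\partial_yU_*$ in real
$L^2$ and $\|u\|_s$ is comparable to $d_s(U,U_*)$. From now on $u$ is
restricted to this subspace, which $\rev$ preserves. If $\mathcal X$ is
the vector field of \eqref{eq:ww}, then
\[
 u_t=X(u):=\mathcal X(U_*+u)+c(u)\,\partial_y(U_*+u).
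\]
The scalar $c(u)$ is determined by orthogonality. It is analytic near
zero in $\cH^2$, and $c(0)=c$. The field $X$ is analytic from
$\cH^{s+1}$ to $\cH^s$ for $s\ge1$, vanishes at zero, and anticommutes
with $\rev$.

The operator $X'(0)$ is the linearization modulo $\partial_yU_*$. Its
eigenvalues are simple. We write them as $i\omega_n$, $n\in\Z$, with
$\omega_{-n}=-\omega_n$ and $|\omega_n|$ comparable to $|n|$. The numbers
$\omega_n/v$ are the eigenvalues of $A/v$. Choose eigenvectors
$\varphi_n$ in the complexified space, with $\|\varphi_n\|_0=1$ and
$\rev\varphi_n=\varphi_{-n}$. This is possible for $n=0$ because
$\varphi_0$ is a multiple of $\partial_\alpha U_\alpha$. Let
$\zeta_n(u)\varphi_n$ be the spectral projections. There is an integer
$\mu_0$ such that, for all integers $s\ge0$,
\begin{equation}\label{eq:basis}
 \|\varphi_n\|_s\le C_s\av n^{s+\mu_0},\qquad
 |\zeta_n(u)|\le C_s\av n^{\mu_0-s}\|u\|_s,\qquad
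 u=\sum_n\zeta_n(u)\varphi_n\quad(u\text{ smooth}).
\end{equation}
Indeed, the polynomial resolvent bounds give polynomial bounds for the
projections. The operator $A$ is elliptic of order one, so the graph
norm of $A^s$ is the $H^s$ norm. This gives the two inequalities.
For completeness, fix $\beta_1$ outside the spectrum and let $u$ be
smooth. The difference between $u$ and the sum of its projections
inside a large circle is, up to sign,
\[
 \frac1{2\pi i}\oint(\beta-\beta_1)^{-m}(A/v-\beta)^{-1}(A/v-\beta_1)^mu\,d\beta .
\]
For large $m$ this tends to zero along the circles used in
Lemma~\ref{lem:continuation}.

A \emph{coefficient} is a map $u\mapsto g(u)$, with values in complex
functions of $y$, that is analytic near zero from $\cH^{s+\mu}$ to $H^s$
for every integer $s\ge1$. The integer $\mu$, independent of $s$, is
its \emph{loss}. It is \emph{even} or \emph{odd} if
$g(\rev u)=\pm\rev g(u)$. We use the same terms for real functionals.
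We write $O(u^N)$ for a coefficient with no Taylor terms of degree less
than $N$. Put
\[
 \dot g=dg(u)X(u),\qquad V=\mathfrak b-c(u),\qquad
 \cD g=\dot g+V\partial_yg .
\]
The coefficient $V$ is real and even, and $V(0)\partial_y=-v\partial_z$.
Each of $\cD$, $\partial_y$ and multiplication by $i$ reverses parity.

\begin{lemma}\label{lem:homological}
There is an integer $\mu_N$ with the following properties.
\begin{enumerate}
\item[(a)] For each real odd coefficient $g$ there is a real even
coefficient $f$ with $\cD f=g+O(u^N)$. Its loss exceeds that of $g$ by
at most $\mu_N$.
\item[(b)] Let $\mathcal R$ be an odd real functional, analytic near
zero in $\cH^s$ for some integer $s\ge2$. There is an even polynomial
$\mathcal G$, continuous on $\cH^{s+\mu_N}$ and vanishing at zero at
least to the order of $\mathcal R$, such that
$|\dot{\mathcal G}-\mathcal R|\le C\|u\|_{s+\mu_N}^{N+2}$ near zero.
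\end{enumerate}
\end{lemma}
\begin{proof}
We solve degree by degree. In degree $m$ the equation in (a) is
\[
 df_m(u)X'(0)u-v\partial_zf_m(u)=g_m(u).
\]
Here $g_m$ is real and odd. It consists of the term of degree $m$ in $g$
and of terms coming from $f_0,\dots,f_{m-1}$, which cost a bounded
number of further derivatives. Polarize, evaluate at
$(\varphi_{n_1},\dots,\varphi_{n_m})$, and take the Fourier coefficient
of index $l$ in $z$. The left side multiplies this number by
\[
 i(\omega_{n_1}+\dots+\omega_{n_m}-lv).
\]
By Theorem~\ref{thm:diophantine} the factor has modulus at least
$\gamma(\max\av{n_i})^{-\tau}$, unless $l=0$ and the nonzero $n_i$ cancel
in pairs. In that case $\rev$ only permutes the arguments. Reflection
preserves the mean in $z$, so the corresponding coefficient of the odd
map $g_m$ vanishes.

Define $f_m$ by division in the first case and by zero in the second.
It is real and even. By \eqref{eq:basis}, its expansion in the
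$\zeta_n(u)$ converges absolutely with $2\mu_0+\tau+2$ more derivatives
than $g_m$ requires. This number does not depend on $s$. Summing over
$m<N$ proves (a). Part (b) is the same argument with $l=0$ and
$m\le N+1$.
\end{proof}

\subsection{The equations for high derivatives}
Fix the integer $\varrho=\mu_N+1$. The integer $s$ will be large in
terms of $\varrho$ and $N$. Every coefficient below has a loss bounded
in terms of $\varrho$ and $N$ alone, although its size may depend on $s$.
For $u=(u_1,u_2)$ put
\[
 W_{2m}=|D|^mu_1,\quad W_{2m-1}=|D|^mu_2,\qquad
 \kappa_{2m}=|q|^2,\quad\kappa_{2m-1}=\mathfrak a .
\]
The $\kappa_n$ are even and positive, by \eqref{eq:taylor}. The $W_n$
are even and satisfy
\[
 W_{n+2}=i\partial_yW_n,\qquad \|W_n\|_{H^{s-n/2}}\le\|u\|_s .
\]

\begin{lemma}\label{lem:high}
For $2s-2\varrho-1\le n\le2s+1$,
\begin{equation}\label{eq:high}
 \cD W_n=-i\kappa_nW_{n+1}+\sum_{l=0}^{6\varrho+1}g_{nl}W_{n-l}+r_n .
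\end{equation}
The $g_{nl}$ are odd coefficients. The map $r_n$ vanishes at zero and is
analytic near zero from $\cH^{s-\varrho}$ to $H^{2\varrho}$.
\end{lemma}
\begin{proof}
Apart from the scalar $c(u)$, the field $X=P_-X$ is built from
$q,R,\bar q,\bar R$ by products, projections and at most one derivative.
Apply $|D|^m=(i\partial_y)^m$, where $m=\lceil n/2\rceil\le s+1$, and
use Leibniz's rule. Terms in which each occurrence of $u$ carries at
most $s-3\varrho$ derivatives go into $r_n$. In each other term one
factor carries more, and the rest carry at most $3\varrho+2$ together.
The commutator $[P_-,g]$ maps $H^{-\varrho-2}$ to $H^{2\varrho}$ when
$g\in H^{3\varrho+3}$, since it only joins indices of opposite signs.
Modulo $r_n$, we may therefore move all projections onto the high
factor. They annihilate it if it is a derivative of $\bar u$. What
remains is a sum of coefficients times derivatives of $u$.

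Under these rules a high derivative of $\mathfrak b$ has the leading
part $\bar q\,u_2$, and one of $\mathfrak a$ has the leading part
$-i\bar R_yu_2$, with the derivatives falling on $u_2$. Neither contains
a high derivative of $u_1$. Thus, besides transport, the only term with
$m+1$ derivatives in the first equation is $|q|^2\partial_y|D|^mu_2$.
The second equation has none, and its only term with $m$ derivatives on
$u_1$ is $-i\mathfrak a|D|^mu_1$. These are the terms
$-i\kappa_nW_{n+1}$, and all others involve $W_{n-l}$ with $l\ge0$.
Taking the odd part of the identity makes the $g_{nl}$ odd. All terms
other than $r_n$ vanish at $u=0$, so $r_n$ does too.
\end{proof}

\subsection{Construction of the energy}
A \emph{form of weight} $m+n$ is a functional
$\Re\av{gW_m\overline{W_n}}$, where $g$ is a coefficient. It has the
parity of $g$. Only indices within $C(\varrho)$ of $2s$ will occur.
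A form of weight at most $4s$ is $O(\|u\|_s^2)$, and it is
$O(\|u\|_s^{N+2})$ if $g=O(u^N)$. A \emph{remainder} is a functional
that is analytic near zero in $\cH^{s-\varrho}$ and vanishes there to
second order. Forms of weight at most $4(s-\varrho)$ are remainders. So
are the terms obtained by pairing $r_m$ with a coefficient times $W_n$,
$n\le2s+1$.

For a real coefficient $f$ define
\begin{align*}
 Q_{2m}[f]&=\Re\av{f(\kappa_{m+1}|W_m|^2+\kappa_mW_{m+1}\overline{W_{m-1}})},&
 Q_{2m+1}[f]&=\Re\av{fW_{m+1}\overline{W_m}},\\
 \widetilde Q_{2m}[f]&=\Re\av{f(\kappa_{m+1}|W_m|^2-\kappa_mW_{m+1}\overline{W_{m-1}})},&
 \widetilde Q_{2m+1}[f]&=\Im\av{fW_{m+1}\overline{W_m}}.
\end{align*}

\begin{lemma}\label{lem:forms}
Every form of weight $n$ equals $Q_n[f]+\widetilde Q_n[\tilde f]$ plus
forms of weight at most $n-2$. For $4(s-\varrho)<n\le4s$, modulo
remainders and forms of weight less than $n$,
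\begin{align}
 \tfrac d{dt}Q_n[f]&=Q_n[\cD f+\nu_nf]+\widetilde Q_n[\tilde\nu_nf],\label{eq:Q}\\
 \tfrac d{dt}\widetilde Q_{n-1}[f]&=\widetilde Q_n[\theta_nf].\label{eq:Qtilde}
\end{align}
Here $\nu_n,\tilde\nu_n$ are real coefficients independent of $f$, and
$\nu_n$ is odd. The factor $\theta_n$ equals $1$ for even $n$ and
$4\mathfrak a|q|^2$ for odd $n$. The reduction preserves parity, and
time differentiation reverses it, term by term.
\end{lemma}
\begin{proof}
Integration by parts replaces $W_{m+2}\overline{W_l}$ by
$W_m\overline{W_{l+2}}$. The error has weight lower by two and
coefficient $-i\partial_yg$. Together with complex conjugation, this
reduces a form of odd weight to the product $W_{m+1}\overline{W_m}$.
It reduces a form of even weight to $|W_m|^2$ or
$W_{m+1}\overline{W_{m-1}}$. The imaginary part of the last product is
$\frac12\partial_y|W_{m-1}|^2$ and gives lower weight. Since the
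$\kappa_m$ are positive, the first assertion follows.

The time derivative of a form is
$\Re\av{(\cD+V_y)(gW_m\overline{W_l})}$. In \eqref{eq:high}, only the
first term on the right raises the weight. Up to integration by parts
it acts as follows:
\begin{align*}
 |W_m|^2&\longmapsto2\kappa_m\Im(W_{m+1}\overline{W_m}),\\
 \Re(W_{m+1}\overline{W_{m-1}})&\longmapsto-2\kappa_{m+1}\Im(W_{m+1}\overline{W_m}),\\
 \Re(W_{m+1}\overline{W_m})&\longmapsto\kappa_{m+1}\Im(W_{m+2}\overline{W_m}),\\
 \Im(W_{m+1}\overline{W_m})&\longmapsto\kappa_m|W_{m+1}|^2
          -\kappa_{m+1}\Re(W_{m+2}\overline{W_m}).
\end{align*}
This gives \eqref{eq:Qtilde}. In the derivative of $Q_n[f]$ the terms of
weight $n+1$ cancel, up to forms of weight $n-1$. The terms of weight
$n$ are $Q_n[\cD f]$ and forms whose coefficients are $f$ times odd
coefficients. Reducing these gives \eqref{eq:Q}.
\end{proof}

\begin{proposition}\label{prop:energy}
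For all large integers $s$ there is a functional $\cE$ such that, for
smooth $u$ near zero in $\cH^s$,
\[
 C^{-1}\|u\|_s^2\le\cE(u)\le C\|u\|_s^2,\qquad
 |\dot\cE(u)|\le C\|u\|_s^{N+2}.
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:homological}(a), choose real even $\psi_n$ with
$\cD\psi_n=-\nu_n+O(u^N)$. With the integrating factor $\exp\psi_n$, the
same lemma solves
\begin{equation}\label{eq:transport}
 \cD f+\nu_nf=g+O(u^N)
\end{equation}
for a real even $f$, whenever $g$ is real and odd.

Start from $Q_{4s}[\exp\psi_{4s}]$. By \eqref{eq:Q}, the $Q_{4s}$ part of
its derivative is $O(\|u\|_s^{N+2})$. By \eqref{eq:Qtilde}, we cancel the
$\widetilde Q_{4s}$ part by adding an even form $\widetilde Q_{4s-1}$.
Now let $n$ decrease from $4s-1$ to $4(s-\varrho)+1$. At step $n$ the
derivative consists of remainders, terms $O(\|u\|_s^{N+2})$, and odd
forms of weight at most $n$. We cancel its $Q_n$ part by adding an even
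form $Q_n[f]$, using \eqref{eq:transport}. We then cancel its
$\widetilde Q_n$ part by adding an even form $\widetilde Q_{n-1}$.
There are $4\varrho$ steps, so the losses remain bounded independently
of $s$. We obtain an even functional $\cE_1$ with
\[
 \dot\cE_1=\mathcal R+O(\|u\|_s^{N+2}),
\]
where $\mathcal R$ is a remainder. Taking odd parts, we may assume that
$\mathcal R$ is odd.

Apply Lemma~\ref{lem:homological}(b) to $\mathcal R$ on
$\cH^{s-\varrho}$. Since $s-\varrho+\mu_N=s-1$, it gives
$\mathcal G=O(\|u\|_{s-1}^2)$ such that the derivative of
$\cE_1-\mathcal G$ is $O(\|u\|_s^{N+2})$. For a positive coefficient $g$,
\[
 \Re\av{g\,|D|W\,\overline W}
 =\av{g\,\bigl||D|^{1/2}W\bigr|^2}+O(\|W\|_{L^2}^2).
\]
We use this with $W=W_{2s-1}$ in the leading form. The forms of lower
weight are $O(\|u\|_{s-1/4}^2)$. By interpolation, for some $c_0>0$,
\begin{equation}\label{eq:garding}
 c_0\|u\|_s^2-C\|u\|_0^2\le\cE_1-\mathcal G\le C\|u\|_s^2 .
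\end{equation}

It remains to control $\|u\|_0$. The even quadratic functional
\[
 \cE_0=\sum_n\av n^{2\mu_0+2}|\zeta_n(u)|^2
\]
is bounded on $\cH^{2\mu_0+2}$ and dominates a multiple of $\|u\|_0^2$,
by \eqref{eq:basis}. The linear flow conserves it, because the
$\omega_n$ are real. So $\dot\cE_0$ is odd and vanishes to third order.
For large $s$, Lemma~\ref{lem:homological}(b) gives
$\mathcal G_0=O(\|u\|_s^3)$ such that the derivative of
$\cE_0-\mathcal G_0$ is $O(\|u\|_s^{N+2})$. By \eqref{eq:garding}, the
sum of $\cE_1-\mathcal G$ and a large multiple of $\cE_0-\mathcal G_0$
has both required properties.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:stability} and~\ref{thm:small}]
Almost every spectrally stable wave satisfies the assumptions of this
section. Take smooth data with $d_s(U(0),U_*)\le\delta$. As long as $u$
is small, Proposition~\ref{prop:energy} gives
$|\dot\cE|\le C\cE^{1+N/2}$. Hence $\|u(t)\|_s\le C\delta$ for
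$|t|\le c_1\delta^{-N}$, with some $c_1>0$. The continuation criterion
shows that the solution exists on this interval. Approximation and
continuous dependence extend the bound to all data in $\cH^s$. Replacing
$N$ by $N+1$ removes $c_1$. This proves Theorem~\ref{thm:stability}.
Together with Proposition~\ref{prop:small}, it gives
Theorem~\ref{thm:small}.
\end{proof}

\appendix
\section{The Stokes expansion at a large prime}\label{app:padic}
We prove Lemma~\ref{lem:padic}. Series are taken in the coordinate $y$
until the last step.

\subsection{Regularity}
The wave satisfies Babenko's equation~\cite[Section~3.2]{HC}
\[
 (c^2|D|-1)Y=Y|D|Y+\tfrac12|D|(Y^2),
\]
with first harmonic $(\rho+\sigma)/2$, mean $-\ep/2+O(\ep^2)$, and
$c^2=1+\ep+O(\ep^2)$. The coefficient of $\rho^m\sigma^n$ in $Y$ is found
from those of lower bidegree by dividing by $|m-n|-1$. When $|m-n|=1$,
the equation gives a coefficient of $c^2$ instead. We accordingly treat
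$(c^2-1)(\rho+\sigma)/2$ as the first harmonic of the unknown. The
unknown is then integral modulo $\mathfrak J_1=(\rho^{p+1},\sigma^{p+1})$.

Linearize at its integral truncation. We get a matrix $\mathcal B$ over
$\Z_p[[\ep]]$ in the basis $1$ and $\rho^n+\sigma^n$, $n\ge1$. We keep the
indices $n<2p$, which suffices modulo
$\mathfrak J_2=(\rho^{2p},\sigma^{2p})$. Modulo $\ep$ the matrix is
triangular. Its diagonal entries are $n-1$ for $n\ne1$, and a unit for
$n=1$. Only the entry at $n=p+1$ is not a unit. Eliminating the other
indices leaves a scalar $\mathfrak d$, and $\mathfrak d\mathcal B^{-1}$
is integral. Near that index the entries are
\[
 \mathcal B_{mn}=(c^2n-1)\delta_{mn}-(|m-n|+m+n)\widehat Y(m-n),
\]
up to terms of high degree. To order $\ep$ only the neighbours $n\pm1$
contribute. With $n=p+1$,
\[
 \mathfrak d=n-1+\ep\Bigl(2n-\frac{(n+1)^2}n-\frac{n^2}{n-2}\Bigr)+O(\ep^2)
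 \equiv p-\ep\pmod{(p,\ep)^2}.
\]

The correction $u\in\mathfrak J_1$ to the truncation satisfies
$\mathcal Bu=f+\mathcal Q(u)$, where $f\in\mathfrak J_1$ is integral and
$\mathcal Q$ is quadratic. Modulo $\mathfrak J_2$, the term
$\mathcal Q(u)$ is divisible by $\ep^p$ and depends only on $u$ modulo
$\ep^p$. Hence
\begin{equation}\label{eq:newton}
 u\equiv\mathcal B^{-1}f+\mathcal B^{-1}\mathcal Q(\mathcal B^{-1}f)
 \pmod{\mathfrak J_2}.
\end{equation}
So $Y$ and $c^2$ are $\{1\}$-regular, with denominator $\mathfrak d^3$.
Then so are $q$, $F'=J/\av J$, $\mathfrak a$ and
$k=c^2/(\av J\mathfrak a)$. The series $\psi=i(F-y)$ solves
$D\psi=F'-1$, which costs at most one factor $p$ modulo $\mathfrak J_2$.

To treat $E=\exp\psi$, split $\psi$ into an integral part and a part in
$(\rho^{p-C},\sigma^{p-C})$. The exponential of the second part reduces
to a quadratic polynomial. That of the first is a product of
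exponentials of monomials, each regular with denominator $p$. Hence all
powers $E^n$, $n\in\Z$, are $\{0,1\}$-regular with a common $C$ and
$\Delta$. The same follows for $E_{ln}$ and for
$\widehat k(h)=\av{kF'E^{-h}\ee^{-ihy}}$.

\subsection{Leading terms}
Now work modulo $(\rho^p,\sigma^{2p})$. The last term of
\eqref{eq:newton} disappears. Thus $c^2$ is integral, and $Y$, $\bar q$
and $F'$ lie in the ring
\begin{equation}\label{eq:simple-pole}
 \Z_p[[\rho,\sigma]]+\sigma^{p+1}\mathfrak d^{-1}\Z_p[[\rho,\sigma]].
\end{equation}
By \eqref{eq:a-series}, $(1-k)/\ep$ lies in the larger ring
$\cK_1=\Z_p[[\rho,\sigma]]+\sigma^p\mathfrak d^{-1}\Z_p[[\rho,\sigma]]$.
Since $\mathfrak d/p\in1-x+p\Z_p[[x]]$, we have $\cK_1\subset\cK$.

Setting $p$ and $\rho$ equal to zero in the spanning set of $\cK$ defines
a ring homomorphism
\[
 \pi:\cK\longrightarrow
 \mathbb F_p[x,\sigma,\eta]/(x^{p'},\ \sigma^{p-1},\ \eta\sigma^{p'},\ \eta^2).
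\]
It respects the relations $\rho\sigma=px$, $\sigma^p=p\eta$ and
$\rho\eta=x\sigma^{p-1}$. Let $\cK_0$ be the subring of the target
generated over $\mathbb F_p$ by $\sigma$ and $\tilde\eta=\eta/(1-x)$. Then
$\pi(\cK_1)\subset\cK_0$, and an element of $\cK_0$ is determined by its
value at $x=0$.

We claim that $E\in\cK$ and $\pi(E)\in\cK_0$. Let $\psi_n$ be the
component of index $n$ in $\psi$. For $n\ne p$ it lies in $\cK_1$.
To find $\psi_p$, write $Z'=\sum_{n\ge0}z_n\rho^n$. Here $z_0=z_1=1$ and
$z_ne^n=2n\widehat Y(n)$ for $n\ge1$. By \eqref{eq:simple-pole},
$z_p\in p\Z_p[[x]]$ and $pz_{p+l}\in\Z_p[[x]]$. Moreover $pz_{p+1}$ is
congruent modulo $p$ to a constant divided by $1-x$. Lagrange's formula
$T=\sum n^{n-1}\sigma^n/n!$ and Wilson's theorem show that the constant
is $-1$. The component of index $p$ in $J=Z'\overline{Z'}$ is
$\sigma^p\sum_{l\ge0}z_{p+l}z_l\ep^l$. Only $l=1$ contributes to the sum
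modulo $p$. Dividing by $p\av J$ gives
\[
 \psi_p\in\cK,\qquad \pi(\psi_p)=-\eta x/(1-x).
\]

In $E=\prod_n\exp\psi_n$, the factors with $n\ne1,p$ lie in $\cK_1$,
because only powers below the $p$th survive. We have
$\psi_1\simeq\sigma$. Also $(p+l)!\simeq-p\,l!$ for $0\le l<p$.
Hence
\[
 \pi(\exp\psi_1)=\pi(\exp\sigma)=(1-\eta)\sum_{l<p-1}\sigma^l/l! .
\]
The claim follows from
\[
 (1-\eta)\Bigl(1-\frac{\eta x}{1-x}\Bigr)=1-\tilde\eta .
\]
The element $E-1$ is nilpotent, so all powers of $E$ and all $E_{ln}$
lie in $\cK$.

A series in $z$ is converted to one in $y$ by the substitution
$\rho\mapsto\rho/E$, $\sigma\mapsto\sigma E$. It fixes $x$ and sends
$\eta$ to $\eta E^p$. It preserves $\cK$ and differs from the identity by
a map that raises the degree, so it is an automorphism of $\cK$. Since
$\pi(E)^p=1$, it induces $\sigma\mapsto\sigma\pi(E)$, $\eta\mapsto\eta$
on the target of $\pi$. This automorphism maps the finite ring $\cK_0$
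onto itself. Therefore $(1-k)/\ep$, written in $z$, lies in $\cK$ and
has its image in $\cK_0$. At $x=0$ that image is $\pi(\exp\sigma)$, by
Lemma~\ref{lem:highest}. Hence it equals
\[
 \Bigl(1-\frac\eta{1-x}\Bigr)\sum_{l<p-1}\frac{\sigma^l}{l!}.
\]
Its coefficients give the two formulas of Lemma~\ref{lem:padic}. \qed

\section{Resolvent bounds and expansions at high frequency}
\label{app:resolvent}
\begin{proof}[Proof of Lemma~\ref{lem:resolvent}]
Norms are taken in $L^2(dz)$. We first invert $\cL(\beta):H^2\to L^2$.

\emph{Away from the real axis.}
Put $g=(D_z-\beta)\phi$. Since $D_z$ is self-adjoint and $k>0$,
\[
 \|(D_z-\beta)kg\|\ge c|\Im\beta|\,\|g\|,\qquad
 \|G\phi\|\le C\bigl(1+|\beta|/|\Im\beta|\bigr)\|g\| .
\]
So $\cL$ has a bounded inverse for $|\Im\beta|\ge C_0|\beta|^{1/2}$,
when $C_0$ and $|\beta|$ are large. It remains to treat the region
$|\Im\beta|\le2C_0|\beta|^{1/2}$, $\Re\beta>0$. There $\Im\sqrt\beta$ is
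bounded.

\emph{Factorization.}
Let $\chi$ be the truncation of $\chi(\sqrt\beta)$ at a high order, and
put
\[
 \cL_0=\bigl(D_z-\beta-(k^{-1}-\chi)\bigr)\,k\,(D_z-\beta-\chi).
\]
By \eqref{eq:riccati}, $\cL_\to-\cL_0$ is multiplication by a function of
size $O(|\beta|^{-2K-1})$. The two outer factors are conjugate to
$D_z-\nu_-$ and $D_z-\nu_+$, where
\[
 \nu_+=\beta+\av\chi_z,\qquad \nu_-=\beta+\av{k^{-1}-\chi}_z .
\]
The conjugating multipliers are periodic exponentials with phases equal
to $\sqrt\beta$ times a real function, plus $O(1)$. They and their
inverses are thus bounded.

Subtracting the equations for the formal solutions
$\chi_\pm=\chi(\pm\lambda)$ gives
\[
 \chi_++\chi_--k^{-1}=-D_z\log\bigl(k(\chi_+-\chi_-)\bigr).
\]
The right side has mean zero. So $\nu_\pm$ agree to high order with
$\lambda^2+\av{\chi(\lambda)}_z$ at $\lambda=\pm\sqrt\beta$. Their
derivatives in $\beta$ are $1+O(|\beta|^{-1/2})$. Hence the roots of
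$\nu_\pm=j$ are simple and lie within $O(|\beta|^{-2K})$ of
$B(\pm\sqrt j,\alpha)$. If $d(\beta)\ge|\beta|^{-K}$, then
$\dist(\nu_\pm,\Z)\ge c|\beta|^{-K}$, and
$\|\cL_0^{-1}\|\le C|\beta|^{2K}$.

\emph{The negative indices.}
Put $\hbar=1/\Re\beta$. In the coordinate $y$, $\hbar^2\cL_0$ is a
semiclassical differential operator with principal symbol
$k(b\xi/v-1)^2$, up to coefficients that are $O(\hbar^{1/2})$ with all
derivatives. It is uniformly elliptic for $\xi\le\xi_0$, with some
$\xi_0>0$. The elliptic parametrix~\cite[Chapter~4]{Zworski} gives
\[
 \||D|P_-\phi\|\le C\hbar\|\cL_0\phi\|+C_n\hbar^n\|\phi\|
 \qquad\text{for every }n .
\]
By \eqref{eq:pencil}, $\|(\cL-\cL_0)\cL_0^{-1}\|=O(1/|\beta|)$. Thus
$\cL$ is invertible, with a polynomial bound.

\emph{The resolvent and the count.}
The lower-left entry of $A-v\beta$ is the invertible multiplier $a$.
Elimination makes $A-v\beta:H^1\times H^2\to L^2\times H^1$ equivalent to
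$\operatorname{diag}(1,\cL(\beta))$, through invertible factors that are
polynomial in $\beta$. With elliptic regularity this gives a polynomial
resolvent bound on $H^1$. The resolvent identity at one fixed nonreal
point gives the bound from $L^2$ to $H^1$. Generalized eigenvectors are
smooth, so the multiplicities of $A/v$ are those of $\cL$.

We use the theorem of Gohberg and Sigal~\cite{GS} on holomorphic
Fredholm families. If $\|(\cL-\cL_0)\cL_0^{-1}\|<1$ on a contour, then
$\cL$ and $\cL_0$ have the same total multiplicity inside, and
multiplicities add under products. For $\cL_0$ the total is the number
of roots of $\nu_\pm\in\Z$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
Consider \eqref{eq:riccati} together with $\beta+\av\chi_z=w^2$. We look
for power series in $e$ whose coefficients are trigonometric
polynomials over the field $\C((1/w))$, with $\beta$ independent of $z$.
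At $e=0$ take $\chi=w$ and $\beta=w^2-w$. After eliminating $\beta$, the
linearization multiplies the harmonic $h\ne0$ of $\chi$ by $h+2w-1$ and
its mean by $2w$. So the solution is unique. The construction of
\eqref{eq:B} gives one solution. The formal eigenvector
$\ee^{iw^2z}u$ of $\cL_\to$, with $u=1+O(e)$, gives another, namely
$\beta=\beta_\to(w)$ and $\chi=w^2-\beta+D_zu/u$. The two coincide.
\end{proof}

\end{document}
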